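# Integral points of the modular curves $X_0^*(N)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every large squarefree $N$ we bound the height of the $S$-integral points of the Atkin–Lehner quotient $X_0^*(N)$ by a polynomial in $N$ and in the largest prime of $S$. The tool is a lower bound for linear forms in abelian logarithms on $J_0(p)$ that depends polynomially on the dimension. It follows that a $\mathbf Q$-curve of large degree $N$ with integral $j$-invariant has height at most $N^C$, whatever its field of definition.

## 1. Introduction.

Let $N$ be squarefree and let $X_0^*(N)$ be the quotient of $X_0(N)$ by its Atkin–Lehner involutions $w_d$. This curve is defined over $\mathbf Q$ and has a single cusp. Let $S$ be a finite set of primes. A non-cuspidal point $P\in X_0^*(N)(\mathbf Q)$ is *$S$-integral* if the $j$-invariants of the points of $X_0(N)$ above it are integral outside $S$. We write $h(P)$ for the largest of the absolute logarithmic heights of these $j$-invariants. Our main result is as follows.

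**Theorem 1.1.** *There are effectively computable absolute constants $p_0$ and $C$ with the following property. If $N$ is squarefree and divisible by a prime $p\ge p_0$, then every $S$-integral point $P$ of $X_0^*(N)$ satisfies*
$$h(P)\le Np^C\Big((\log N)^{15}+\sum_{\ell\in S}\ell^2\Big).$$

A *$\mathbf Q$-curve* is an elliptic curve over $\overline{\mathbf Q}$ that is isogenous to all its conjugates. By Elkies [11], every $\mathbf Q$-curve without complex multiplication (CM) is isogenous to a curve lying above a rational point of some $X_0^*(N)$ with $N$ squarefree. We call the latter curves *$\mathbf Q$-curves of degree $N$*. A large squarefree number has a prime factor $p\ge p_0$, so Theorem 1.1 has the following consequence.

**Theorem 1.2.** *There are effectively computable absolute constants $N_0$ and $C$ with the following property. Let $E$ be a $\mathbf Q$-curve of degree $N\ge N_0$ with potentially good reduction in all residue characteristics greater than $\ell_0\ge1$. Then $h(j(E))\le N^C\ell_0^3$. In particular $h(j(E))\le N^C$ when $j(E)$ is an algebraic integer.*

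Schoof and Tzanakis [23] found the integral points of the non-split Cartan curve of level 11. That curve is elliptic of rank one, and they combined a known generator with a lower bound for linear forms in elliptic logarithms. The work on general levels has used modular units instead, either with Baker's method [1, 2] or with Runge's [4]. The curve $X_0^*(N)$ has no non-constant units. One can lift $P$ to a curve that has some, but only over a field whose discriminant is not bounded in terms of $N$ and $S$. The conductor is not bounded either, so von Känel's effective Shafarevich theorem [16] does not apply. Assuming a conjecture of Brumer, Parent [21] bounded the height of the quadratic points of $X_0(p)$ by a polynomial in $p$. His theorem excludes precisely the points above $X_0^*(p)(\mathbf Q)$.

We return to the method of [23] and make it uniform in the level. Heegner points take the place of the generator. They span a part of $J_0(p)(\mathbf Q)$ of rank one over the Hecke algebra, which Dogra and Le Fourn [9] used for quadratic Chabauty. The general bounds for abelian logarithms [6, 12] have constants that are more than exponential in the dimension, which here is about $p/12$. Theorem 3.1 removes this loss by using all the Hecke translates of the linear form at once.

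Elkies conjectured that for large $N$ all non-cuspidal rational points of $X_0^*(N)$ are CM points. We do not prove this, even for integral points, nor the corresponding statement for non-split Cartan curves. We have not computed the constants.

Section 2 contains the inequalities we need on $J_0(p)$. In section 3 we prove the lower bound for the linear form. In section 4 we apply it to the modular curve and prove Theorem 1.1.

## 2. Inequalities on $J_0(p)$.

Throughout, $p$ is a sufficiently large prime. All implied constants are absolute and effective. For a place $v$ of a number field $k$ we put $n_v=[k_v:\mathbf Q_v]/[k:\mathbf Q]$. Heights, Arakelov degrees and intersection numbers are normalized accordingly.

Let $J=J_0(p)$ and let $\mathcal N$ be the set of normalized newforms $f=\sum a_k(f)q^k$ of weight 2 and level $p$. We have $\#\mathcal N=\dim J<p$ and $|a_k(f)|\le2k$. The Hecke algebra $\mathbf T$ embeds as a lattice in $\mathbf R^{\mathcal N}$ by $t\mapsto(t_f)$, and we put $|t|=\max|t_f|$.

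All subsets $\mathcal F\subset\mathcal N$ below are Galois stable. We write $e_{\mathcal F}\in\mathbf T\otimes\mathbf Q$ for the corresponding idempotent. We put $\mathbf T_{\mathcal F}=e_{\mathcal F}\mathbf T$ and $K_{\mathcal F}=\mathbf T_{\mathcal F}\otimes\mathbf Q$, and we let $O_{\mathcal F}$ be the maximal order of $K_{\mathcal F}$. The *support* of an element of $\mathbf T$ or of $J(\mathbf Q)\otimes\mathbf Q$ is the smallest $\mathcal F$ such that $e_{\mathcal F}$ fixes it.

Write $J(\mathbf C)=V/\Lambda$. A vector $z\in V$ has coordinates $z_f=z(f\,dq/q)$, on which complex conjugation acts in the usual way. Let $\Lambda^+$ and $\Lambda^-$ be the lattices of real and of purely imaginary periods. Each spans a free $\mathbf T\otimes\mathbf Q$-module of rank one.

Let $L$ be a symmetric line bundle on $J$ over $\mathbf Q$ that gives four times the principal polarization. It is very ample. Let $\hat h$ be its canonical height and $\|\cdot\|$ the norm defined by its Riemann form. Up to an absolute factor, $\|z\|^2=\sum|z_f|^2/\langle f,f\rangle$, where $\langle f,f\rangle=\int|f|^2dx\,dy\gg1$. Hence $\|z\|\ll p\max|z_f|$. Since $\mathbf T$ is self-adjoint, $\|tz\|\le|t|\,\|z\|$ and $\hat h(tx)\le|t|^2\hat h(x)$.

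**Lemma 2.1.**

(a) *The operators $T_1,\dots,T_p$ span $\mathbf T\otimes\mathbf Q$. For every $\mathcal F$, the covolumes of $\mathbf T_{\mathcal F}$ and $O_{\mathcal F}$ in $\mathbf R^{\mathcal F}$ and the index $[O_{\mathcal F}:\mathbf T_{\mathcal F}]$ lie between $1$ and $p^{O(\#\mathcal F)}$.*

(b) *The lattice $\Lambda$ is generated by $p$ vectors of norm $p^{O(1)}$. Its non-zero vectors have norm at least $p^{-O(1)}$.*

(c) *There are $\omega^\pm\in\Lambda^\pm$ of norm $p^{O(1)}$ with no vanishing coordinate.*

**Proof.** A non-zero cusp form cannot vanish to order greater than $p$ at $\infty$. This gives the first assertion of (a). Hadamard's inequality then bounds the covolume of $\mathbf T_{\mathcal F}$. That covolume is the product of the other two quantities, and both are at least 1.

The group $\Gamma_0(p)/\pm1$ is generated by $p$ matrices with lower left entry $p$, namely the conjugates of Rademacher's generators by $w_p$. Such a matrix maps a point of imaginary part $1/p$ to another one. The coordinates of its period are therefore at most $4\sum_ke^{-2\pi k/p}\ll p$. A non-zero period has a non-zero integral symplectic product with one of these generators. This proves (b).

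For (c), add to or subtract from each generator its complex conjugate, and take a combination with coefficients in $\{0,\dots,p\}$. A product of fewer than $p$ non-zero linear forms cannot vanish on all such combinations. ∎

**Lemma 2.2.** *Every non-cuspidal $y\in X_0(p)(\overline{\mathbf Q})$ satisfies $\hat h(y-\infty)\le p^{O(1)}(h(j(y))+1)$.*

**Proof.** Put $\alpha=j(y)$ and suppose first that $\alpha\ne0,1728$. Near $y$ the function $j(p\tau)$ is a power series in $j-\alpha$, and it is a root of the modular polynomial $\Phi_p(j,\cdot)$. The discriminant $R\in\mathbf Z[j]$ of $\Phi_p$ has degree and logarithmic height $p^{O(1)}$, by [8].

Let $\sigma_v$ be the $v$-adic distance from $\alpha$ to the zeroes of $R$ other than $\alpha$. We use the theorem of Dwork, Robba, Schmidt and van der Poorten [3, section 4]. It says that the series converges for $|j-\alpha|_v<\sigma_v/c_v$, where $c_v=(p+1)\ell$ if $v$ lies over a prime $\ell\le p+1$ and $c_v=1$ otherwise. Put $r_v=\min(1,\sigma_v/c_v)$, and halve this at the infinite places. Then
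$$\sum_vn_v\log(1/r_v)\le p^{O(1)}(h(\alpha)+1).$$

The function $j$ maps a $v$-adic neighborhood of $y$ isomorphically onto the disc $|j-\alpha|_v<r_v$. Let $g_v$ be $\log(r_v/|j-\alpha|_v)$ on this neighborhood and zero elsewhere. These Green functions define a semipositive adelic metric on $\mathcal O(y)$. Call the result $\bar y$. Each $g_v$ vanishes on the support of its own curvature measure. So the self-intersection of $\bar y$ is the degree of its restriction to $y$. Computing with the section $1/(j-\alpha)$ gives $\bar y^2=\sum n_v\log r_v$.

Let $H$ be the pull-back by $j$ of $\mathcal O(1)$ with the metric that defines the Weil height. Then $H^2=0$ and
$$\bar y\cdot H=h(\alpha)+\sum_vn_v\int g_v\,c_1(H)_v\le h(\alpha)+O(1).$$
Indeed, since $r_v\le1$, the integrals vanish at finite places and are bounded at infinite places. The class $\bar y-H/(p+1)$ has degree zero and equals $y-\infty$ in $J\otimes\mathbf Q$. By the arithmetic Hodge index theorem [26], $\hat h(y-\infty)\ll-(\bar y-H/(p+1))^2$. This gives the bound.

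If $\alpha$ is $0$ or $1728$, take a point $y'$ in $T_{11}y$. Then $y$ occurs in $T_{11}y'$. The point $y'$ and the other points of $T_{11}y'$ have CM by orders of conductor 11 or 121, so the first case applies to them. The bound for $y$ follows. ∎

**Lemma 2.3.** *There are an absolute constant $\delta>0$, a set $\mathcal H\subset\mathcal N$ with $\#\mathcal H\ge4\delta p$ and a point $Q\in J(\mathbf Q)$ with the following properties.*

(a) *The involution $w_p$ acts as $+1$ on the forms in $\mathcal H$, and $e_{\mathcal H}(J(\mathbf Q)\otimes\mathbf Q)$ is free over $K_{\mathcal H}$ with basis $e_{\mathcal H}Q$.*

(b) *We have $\hat h(Q)\le p^{O(1)}$, and $Q=\exp u$ for a real $u\in V$ with $\|u\|\le p^{O(1)}$.*

**Proof.** Let $\mathcal H$ be the set of $f$ for which $L(f,s)$ has a simple zero at the center. It is Galois stable [14] and contains a positive proportion of $\mathcal N$, by Kowalski and Michel [18]. Its forms have sign $-1$, so $w_p=+1$ on them. By Gross–Zagier and Kolyvagin–Logachev [14, 17], the module in (a) is free of rank one.

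For integers $k,r$ with $\Delta=r^2-4pk<0$, let $y_{k,r}\in J(\mathbf Q)\otimes\mathbf Q$ be the class of the Heegner divisor $P_{\Delta,r}+P_{\Delta,-r}$ of [13], corrected to degree zero by a multiple of $\infty$. By [14] and Waldspurger's theorem on quadratic twists [25], every $f\in\mathcal H$ lies in the support of some $y_{k,r}$.

By Borcherds' form of the Gross–Kohnen–Zagier theorem [5, 13], the series $\sum y_{k,r}q^k\zeta^r$ is a Jacobi form of weight 2 and index $p$. The first non-zero Taylor coefficient of a non-zero such form is a modular form of level one and weight at most $2p+2$; see [10, sections 1 and 3]. So every $f\in\mathcal H$ already lies in the support of some $y_{k,r}$ with $k\le p$.

There are $p^{O(1)}$ such divisors. Each is a sum of $p^{O(1)}$ points with weights $1$, $\frac12$ or $\frac13$, whose $j$-invariants have height $O(p)$. By Lemma 2.2 the points $6y_{k,r}\in J(\mathbf Q)$ have height $p^{O(1)}$. As in Lemma 2.1(c), some combination of them with coefficients in $\{0,\dots,p\}$ has support containing $\mathcal H$. By Lemma 2.1(b) it has a logarithm $u'$ of norm $p^{O(1)}$. Let $Q$ be twice this combination and put $u=u'+\overline{u'}$. ∎

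The size of $\mathcal H$ matters because of the next lemma.

**Lemma 2.4.** *Let $\#\mathcal F\ge\delta p$, let $Z\ge1$, and let $\beta\in K_{\mathcal F}$ satisfy $h(\beta_f)\le\log Z$ for all $f\in\mathcal F$. Then there is a non-zero $t\in\mathbf T$, supported in $\mathcal F$, with $t\beta\in\mathbf T$ and $|t|\le p^{O(1)}Z$.*

**Proof.** Put $I=\mathbf T\cap K_{\mathcal F}$. The quotient $\mathbf T/I=\mathbf T_{\mathcal N\setminus\mathcal F}$ has covolume at least 1. So the covolume of $I$, and with it $[O_{\mathcal F}:I]$, is at most $p^{O(p)}$. The ideal $\mathfrak d=\{a\in O_{\mathcal F}:a\beta\in O_{\mathcal F}\}$ has index at most $Z^{\#\mathcal F}$. Therefore the lattice $\{a\in\mathfrak d:a\in I,\ a\beta\in I\}$ has covolume at most $Z^{\#\mathcal F}p^{O(p)}$. Its rank is $\#\mathcal F\ge\delta p$, and Minkowski's theorem gives $t$. ∎

We next recall a theorem of Bost ([7, section 4]; see also [6, 12]). Let $G$ be an abelian variety over $\mathbf Q$, let $\mathcal M$ be a symmetric ample line bundle on $G$, and let finitely many points of $G(\mathbf Q)$ be given. Over a suitable number field $k$ there is an open subgroup scheme $\mathcal G$ of the Néron model to which the given points extend. The bundle $\mathcal M$ extends to a hermitian line bundle on $\mathcal G$ with translation invariant curvature, in such a way that:

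- the Arakelov degree of $x^*\mathcal M$ is $\hat h_{\mathcal M}(x)$ for each given point $x$;
- the module $\mathcal E=H^0(\mathcal G,\mathcal M)$, with the $L^2$-norms for the Haar probability measures, is semistable of slope $-\frac12h_F(G)+\frac14\log\operatorname{rank}\mathcal E+O(\dim G)$.

Here $h_F$ is the stable Faltings height. We have $h_F(J)\le p^{O(1)}$ by [15].

We apply this to abelian subvarieties $G$ of $J$ or $J^2$ of volume at most $\exp(p^{O(1)})$, with $\mathcal M$ induced by $L^D$. Both $G$ and $\mathcal M$ are defined over $\mathbf Q$, so the complex torus is the same at every infinite place $v$. There a section $s$ corresponds to an entire function $\vartheta_v$ on $\operatorname{Lie}G(\mathbf C)$, and
$$\|s(\exp z)\|_v=|\vartheta_v(z)|\,e^{-\pi D\|z\|^2/2},\qquad|\vartheta_v(z)|\le\exp\big(p^{O(1)}+2D(\|z\|+1)^2\big)\|s\|_v.\tag{1}$$
The second formula is the mean value inequality on a ball of radius $p^{-O(1)}$, which injects into $G(\mathbf C)$ by Lemma 2.1(b).

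For $x\in J(\mathbf Q_\ell)$, let $\operatorname{ord}_\ell x$ be the largest $i\le\infty$ such that $x\equiv0\bmod\ell^i$ in the Néron model.

**Lemma 2.5.** *Let $x\in J(\mathbf Q)$.*

(a) *If $x=\exp z$ with $z\neq0$, then $-\log\|z\|\le\hat h(x)+p^{O(1)}$.*

(b) *If $x\ne0$, then $\operatorname{ord}_\ell(x)\log\ell\le\hat h(x)+p^{O(1)}$ for every prime $\ell$.*

**Proof.** For $x=0$, part (a) follows from Lemma 2.1(b). So let $x\ne0$. We may take $z$ of minimal norm, so that $\|z\|\le p^{O(1)}$.

Apply Bost's theorem to $J$, $L$ and the points $0,x$. Since $L$ is very ample, the evaluation map $\mathcal E\to0^*L\oplus x^*L$ has rank 2. Its second exterior power has norm at most $\ell^{-\operatorname{ord}_\ell x}$ at the places over $\ell$. At the infinite places its norm is at most $\exp(p^{O(1)})\|z\|$, by (1) and Cauchy's estimate for $\vartheta_v(z)-\vartheta_v(0)$. By semistability, a quotient of $\mathcal E$ of rank 2 has degree at least $-p^{O(1)}$. Hence
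$$-\log\|z\|+\sum_\ell\operatorname{ord}_\ell(x)\log\ell\le\hat h(x)+p^{O(1)},$$
and both parts follow. ∎

**Lemma 2.6.** *Let $\eta\ge1$ and $r\le p$. Let $x_0,\dots,x_r\in J(\mathbf Q)$ have height at most $e^\eta$, and suppose that $x_0$ lies in the $\mathbf Q$-span of the others. Then there is a relation $m_0x_0=\sum_{i\ge1}m_ix_i$ in integers with $m_0\ge1$ and $|m_i|\le\exp(p^{O(1)}\eta)$ for all $i$.*

**Proof.** By Lemma 2.5(a), the rational points of height at most 1 are at distance at least $\exp(-p^{O(1)})$ from each other in $J(\mathbf C)$. This torus has volume $4^{\dim J}$, so there are at most $\exp(p^{O(1)})$ of them. This bounds the order of the torsion subgroup. It also shows that every non-torsion point has height at least $\exp(-p^{O(1)})$.

We may assume that $x_1,\dots,x_r$ are independent. For the norm $\sqrt{\hat h}$ they span a lattice of covolume at most $e^{r\eta/2}$. By Minkowski's theorem, the lattice spanned by $x_0,\dots,x_r$ has covolume at least $\exp(-p^{O(1)})$. Let $m_0$ be the index of the first lattice in the second, multiplied by the order of the torsion subgroup. Cramer's rule bounds the other coefficients. ∎

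## 3. The linear form.

We keep $\delta$, $\mathcal H$, $Q$, $u$ and $\omega^\pm$ from section 2.

**Theorem 3.1.** *Let $\mathcal F\subset\mathcal H$ with $\#\mathcal F\ge2\delta p$, and let $\eta\ge1$. If an integer $m\ge1$ and an operator $b\in\mathbf T$ satisfy $m,|b|\le e^\eta$, then*
$$\|e_{\mathcal F}(mu-b\omega^+)\|\ge\exp(-p^{O(1)}\eta^{15}).$$

The proof follows Gelfond's method. The auxiliary function is of the kind introduced by Waldschmidt [24]. We construct it by twisting the norms of Bost's bundle and applying an absolute Siegel lemma, as in [6].

**Proof.** Put $\beta=e_{\mathcal F}b/m$ and $\varepsilon=\|e_{\mathcal F}u-\beta\omega^+\|$. Let $M=\lceil p^{C_0}\eta\rceil$, where $C_0$ is an absolute constant that is large compared with the implied constants below. None of those depends on $C_0$. Put
$$D=M^8,\qquad U=M^{15}.$$
It suffices to derive a contradiction from $\varepsilon\le e^{-2U}$.

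*Step 1. Removing the components where $\beta$ has small height.* Suppose that $h(\beta_f)\le3\log M$ for at least $\delta p$ forms $f\in\mathcal F$. Lemma 2.4 gives $t\ne0$, supported on these forms, with $t\beta\in\mathbf T$ and $|t|\le p^{O(1)}M^3$. The point $tQ$ has infinite order and height at most $p^{O(1)}M^6$. It has the logarithm $tu-t\beta\omega^+$, of norm at most $|t|\varepsilon$. This contradicts Lemma 2.5(a).

So $h(\beta_f)>3\log M$ for at least $\delta p$ forms in $\mathcal F$. Lemma 2.4, with $0$ in place of $\beta$, gives a non-zero $t\in\mathbf T$ supported on these forms with $|t|\le p^{O(1)}$. Put
$$A=tJ,\qquad g=\dim A,\qquad G=A\times A,\qquad W=\{(\beta z,z):z\in\operatorname{Lie}A\}.$$

The period lattice of $A$ contains $t\Lambda$, so $\operatorname{vol}A\le p^{O(g)}$. The isogeny $A\times A^\perp\to J$ has degree at most $(\operatorname{vol}A)^2$, and $h_F(A^\perp)\ge-O(p)$ by Bost's lower bound. Hence $h_F(G)\le p^{O(1)}$.

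For $a\in t\mathbf T$ with $|a|\le2gM^3$ we put
$$v_a=(au,a\omega^+),\qquad x_a=\exp v_a=(aQ,0)\in G(\mathbf Q).$$
The distance from $v_a$ to $W$ is at most $|a|\varepsilon$. Choose $R\le p^{O(1)}M^3$ such that $\|v_a\|\le R-2$ for all these $a$.

*Step 2. The auxiliary section.* Apply Bost's theorem to $G$, the bundle $\mathcal M$ induced by $L^D$ on both factors, and the points $x_a$. The rank $\rho$ of $\mathcal E$ satisfies $D^{2g}\le\rho\le(p^{O(1)}D)^{2g}$. Since $DR^2\le p^{O(1)}M^{14}$, formula (1) gives
$$|\vartheta_v(z)|\le e^{U/100}\|s\|_v\qquad\text{for }\|z\|\le3R.\tag{2}$$

Let $\Pi_vs$ be the part of degree less than $U$ of the Taylor series at $0$ of $\vartheta_v|_W$. It lies in a space of polynomials of dimension at most $U^g$. We give this space the $L^2$-norm for the probability measure on the sphere of radius $R$ in $W$. By (2), the map $\Pi_v$ has norm at most $e^{U/100}$. At every infinite place we replace the norm of $\mathcal E$ by
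$$\|s\|_v'=\big(\|s\|_v^2+e^{2U}\|\Pi_vs\|^2\big)^{1/2},$$
and we keep the norms at the finite places. This lowers the slope by at most $2U\cdot U^g/\rho\le2U/M$.

By Zhang's theorem on successive minima [27], a hermitian bundle of rank $\rho$ and slope $\mu$ has a non-zero vector over $\overline{\mathbf Q}$ of height at most $-\mu+\frac12\log\rho+1$. After enlarging $k$ we therefore find a section $s\ne0$ with
$$\sum_vn_v\log\|s\|'_v\le U/100.\tag{3}$$

On the ball of radius $R$ in $W$, the polynomial $\Pi_vs$ is bounded by $U^{g/2}$ times its $L^2$-norm, hence by $U^{g/2}e^{-U}\|s\|_v'$. By (2), the rest of the Taylor series is bounded there by $2\cdot3^{-U}e^{U/100}\|s\|_v$. Also by (2), the gradient of $\vartheta_v$ is bounded by $e^{U/100}\|s\|_v$ on the ball of radius $R$ in $\operatorname{Lie}G(\mathbf C)$. Since $\varepsilon\le e^{-2U}$, we obtain at every infinite place
$$|\vartheta_v(v_a+w)|\le e^{-U/2}\|s\|_v'\qquad\text{for }w\in W,\ \|w\|\le1.\tag{4}$$

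*Step 3. The section vanishes to order greater than $2gM^{14}$ along $W$ at every $x_a$.* The tangent vector $d/dq$ of $X_0(p)$ at $\infty$ gives a vector $\partial$ in the Lie algebra of the Néron model of $J$ over $\mathbf Z$. All its coordinates are 1. For $1\le i\le p$, let $\xi_i$ be its image under the homomorphism $(btT_i,mtT_i):J\to G$. The vectors $\xi_i$ span $W$, lie in $\operatorname{Lie}\mathcal G$, and have norm at most $\Xi=p^{O(1)}e^\eta$.

Suppose that the order $\kappa$ of $s$ along $W$ at $x_a$ is at most $2gM^{14}$. Then some product of $\kappa$ of the invariant derivations $\xi_i$, applied to $s$, gives a non-zero element $\gamma$ of the fiber $x_a^*\mathcal M\otimes k$. This element does not depend on the local trivialization of $\mathcal M$, because the derivatives of lower order vanish.

At finite places $\|\gamma\|_v\le\|s\|_v$. At infinite places, (1), (4) and Cauchy's inequality give
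$$\|\gamma\|_v\le(\kappa\Xi)^\kappa e^{-U/2}\|s\|'_v\le e^{-U/4}\|s\|'_v.$$
With (3) we find
$$D\,\hat h(aQ)=-\sum_vn_v\log\|\gamma\|_v\ge U/5.$$
This is impossible, since $D\,\hat h(aQ)\le p^{O(1)}M^{14}$.

*Step 4. The zero estimate.* We use Nakamaye's form [20, Theorem 1] of Philippon's zero estimate. Let $\Sigma$ be a finite subset of $G$ containing $0$, and let $T\ge0$ be an integer. Suppose that a non-zero section of $\mathcal M$ vanishes to order greater than $T\dim G$ along $W$ at all sums of $\dim G$ elements of $\Sigma$. Then there is an abelian subvariety $B\ne G$ such that
$$\binom{T+c_W}{c_W}\cdot\#\big((\Sigma+B)/B\big)\cdot\deg_{\mathcal M}B\le\deg_{\mathcal M}G,\tag{5}$$
where $c_W$ is the codimension of $W\cap\operatorname{Lie}B$ in $W$. By Step 3 this applies with $T=M^{14}$ and $\Sigma=\{x_a:|a|\le M^3\}$.

By Ribet [22], $\operatorname{End}(J_{\overline{\mathbf Q}})\otimes\mathbf Q=\mathbf T\otimes\mathbf Q$. So $B$ is given by a subspace $Y_{\mathcal O}\subset K_{\mathcal O}^2$ for each Galois orbit $\mathcal O$ in the support of $t$. We divide the orbits with $Y_{\mathcal O}\ne K_{\mathcal O}^2$ into three types:

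- type 0, if $Y_{\mathcal O}=0$;
- type 1, if $Y_{\mathcal O}$ is a line other than $K_{\mathcal O}\cdot(\beta,1)$;
- type 2, if $Y_{\mathcal O}=K_{\mathcal O}\cdot(\beta,1)$.

Let $g_i$ be the number of forms in orbits of type $i$, and let $\mathcal F'$ be the set of all these $g_0+g_1+g_2$ forms. The codimension of $B$ is $c=2g_0+g_1+g_2\ge1$, and $c_W=g_0+g_1$.

For orbits of type 0 or 2 we have $(1,0)\notin Y_{\mathcal O}$. Since the support of $Q$ contains $\mathcal O$, the relation $x_a\in B$ forces $e_{\mathcal O}a=0$ for these orbits. Among the operators $tT_i$ with $i\le p$ there are $g_0+g_2$ whose restrictions to these orbits are independent. Therefore
$$\#\big((\Sigma+B)/B\big)\ge\big(M^3p^{-O(1)}\big)^{g_0+g_2}.\tag{6}$$

The degree of an abelian subvariety for $L$ is its volume times the factorial of its dimension. So
$$\deg_{\mathcal M}G/\deg_{\mathcal M}B\le(2pD)^c\operatorname{vol}(G/B),$$
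where the last volume is taken for the quotient norm. We claim that
$$\operatorname{vol}(G/B)\le p^{O(c)}M^{-6g_2}.\tag{7}$$

The period lattice of $G/B$ contains the image of $(\mathbf T_{\mathcal F'}t\omega^+\oplus\mathbf T_{\mathcal F'}t\omega^-)^2$. Replacing $\mathbf T_{\mathcal F'}$ by $O_{\mathcal F'}$ enlarges this image by an index at most $[O_{\mathcal F'}:\mathbf T_{\mathcal F'}]^4\le p^{O(c)}$. The enlarged lattice is an orthogonal sum over the orbits and the two signs. Let $\nu_{\mathcal O}$ be the covolume of the image of $O_{\mathcal O}^2$ in $(K_{\mathcal O}^2/Y_{\mathcal O})\otimes\mathbf R$. Since $\|t\omega^\pm\|\le p^{O(1)}$, we get
$$\operatorname{vol}(G/B)\le p^{O(c)}\prod_{\mathcal O\subset\mathcal F'}\nu_{\mathcal O}^2.$$

If $Y_{\mathcal O}$ is $0$ or $K_{\mathcal O}\cdot(1,0)$, then $\nu_{\mathcal O}$ is $\operatorname{covol}(O_{\mathcal O})^2$ or $\operatorname{covol}(O_{\mathcal O})$ respectively. If $Y_{\mathcal O}=K_{\mathcal O}\cdot(\alpha,1)$, the map $(y_1,y_2)\mapsto y_1-\alpha y_2$ shows that
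$$\nu_{\mathcal O}=\frac{\operatorname{covol}(O_{\mathcal O}+\alpha O_{\mathcal O})}{\prod_{f\in\mathcal O}(1+\alpha_f^2)^{1/2}}\le\operatorname{covol}(O_{\mathcal O})\,e^{-\#\mathcal O\cdot h(\alpha)}.$$
For type 2 we have $h(\alpha)>3\log M$ by Step 1. With Lemma 2.1(a) this proves (7).

The binomial coefficient in (5) is at least $(M^{14}/p)^{c_W}$. Substituting (6) and (7), we obtain
$$M^{14(g_0+g_1)+3(g_0+g_2)}\le p^{O(c)}M^{8(2g_0+g_1+g_2)-6g_2}.$$
This says that $M^{g_0+6g_1+g_2}\le p^{O(c)}$. The exponent on the left is at least $c/2$, so $M\le p^{O(1)}$. This contradicts the choice of $C_0$. ∎

## 4. The modular curve.

Let $N$, $p$, $S$ and $P$ be as in Theorem 1.1. We first express $h(P)$ in terms of the distances from $P$ to the cusp.

Let $v$ be a place of $\mathbf Q$. For $q\in\mathbf C_v$ with $0<|q|_v<1$, let $E_q=\mathbf C_v^*/q^{\mathbf Z}$ be the Tate curve. Let $\lambda_v$ be the maximum of $-\log|q|_v$ over the $q$ for which $(E_q,\mu_N)$ lies above $P$, and let $q_v$ attain it. If there is no such $q$, put $\lambda_v=0$. This is the case for every prime outside $S$.

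**Lemma 4.1.** *We have $h(P)\le N\sum_v\lambda_v+O(1)$. If $\ell$ is a prime with $\lambda_\ell>0$, then $q_\ell\in\mathbf Q_\ell$.*

**Proof.** Let $(E_{q'},C')$ lie above $P$. Let $d$ be the product of the primes $r\mid N$ with $C'[r]\ne\mu_r$. Then $w_d(E_{q'},C')=(E_q,\mu_N)$ for some $q$ with $q^d=q'$. Hence $-\log|q'|_v\le N\lambda_v$.

At a finite place, every curve with $|j|_v>1$ is an $E_{q'}$ with $|j|_v=|q'|_v^{-1}$. At the infinite place we can choose $q'$ with $\log^+|j|\le-\log|q'|+O(1)$. This gives the inequality.

The $j$-invariants above $P$ are the numbers $j(q_\ell^d)$ with $d\mid N$. They form a Galois stable set and have distinct valuations. So $j(q_\ell)$ lies in $\mathbf Q_\ell$, and therefore $q_\ell$ does too. ∎

**Proof of Theorem 1.1.** Put $\eta=\log(N(h(P)+2))$. Let $\pi:X_0(N)\to X_0(p)$ be the map $(E,C')\mapsto(E,C'[p])$, and let $\tilde P$ lie above $P$. The divisor
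$$\sum_{d\mid N}\big(\pi w_d\tilde P-\pi w_d\infty\big)$$
does not depend on the choice of $\tilde P$, so it defines a point $x\in J(\mathbf Q)$. The cusps of $X_0(p)$ differ by a torsion point, so Lemma 2.2 gives $\hat h(x)\le N^2p^{O(1)}(h(P)+1)\le e^{O(\eta)}$.

Taking $\tilde P=(E_q,\mu_N)$ with $q=q_v$, we find
$$x=(1+w_p)\sum_{d\mid N/p}\big((E_{q^d},\mu_p)-\infty\big).$$
The parameter $q$ is a formal coordinate on $X_0(p)$ along the cusp $\infty$ over $\mathbf Z$. So for every prime $\ell$ we have
$$\lambda_\ell\le\operatorname{ord}_\ell(x)\log\ell.\tag{8}$$
Moreover $x$ has a $v$-adic logarithm $z_v$ with coordinates
$$z_{v,f}=(1+w_{p,f})\sum_{d\mid N/p}\ \sum_{k\ge1}\frac{a_k(f)}kq_v^{dk},\tag{9}$$
where $w_{p,f}=\pm1$ is the eigenvalue of $w_p$ on $f$.

The term $d=k=1$ dominates in (9) if $v=\ell$ and $\lambda_\ell>\log\ell$, and also if $v=\infty$ and $\lambda_\infty\ge3$. In these cases $z_{v,f}\ne0$ for all $f\in\mathcal H$. This is Mazur's use of the $q$-expansion at the cusp [19]. In the second case we also have $\|z_\infty\|\le p^{O(1)}e^{-\lambda_\infty}$.

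Let $\mathcal F$ be the intersection of $\mathcal H$ with the support of $x$.

*The case $\#\mathcal F<2\delta p$.* The $\ell$-adic logarithm is $\mathbf T$-linear and kills torsion, so $z_{\ell,f}=0$ for $f\in\mathcal H\setminus\mathcal F$. Hence $\lambda_\ell\le\log\ell$ for every $\ell$.

Lemma 2.4 gives $t\ne0$ supported in $\mathcal H\setminus\mathcal F$ with $|t|\le p^{O(1)}$. The point $tx$ is torsion. If $\lambda_\infty\ge3$, then $tz_\infty$ is a non-zero logarithm of $tx$, and Lemma 2.5(a) gives $\lambda_\infty\le p^{O(1)}$. The theorem now follows from Lemma 4.1.

*The case $\#\mathcal F\ge2\delta p$.* Put $m_1=[O_{\mathcal N}:\mathbf T]\le p^{O(p)}$, so that $m_1e_{\mathcal F}\in\mathbf T$. By Lemma 2.3(a), the point $(m_1e_{\mathcal F})Q$ lies in the $\mathbf Q$-span of $T_1x,\dots,T_px$. Lemma 2.6 gives a positive multiple $m$ of $m_1$ and an operator $a\in\mathbf T$ with
$$(me_{\mathcal F})Q=ax,\qquad m,|a|\le\exp(p^{O(1)}\eta).\tag{10}$$

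We first treat a prime $\ell\in S$. By Lemma 2.4 there is a $t\ne0$ supported in $\mathcal F$ with $|t|\le p^{O(1)}$. Put
$$y=2(1+\ell-T_\ell)\,tQ\quad\text{if }\ell\ne p,\qquad y=(p-1)(p^2-1)\,tQ\quad\text{if }\ell=p.$$
This point has infinite order and height at most $p^{O(1)}\ell^2$. It reduces to zero modulo $\ell$. For $\ell\ne p$ this is the Eichler–Shimura relation. For $\ell=p$ it holds because the component group has order dividing $p-1$ and the identity component is a torus split over $\mathbf F_{p^2}$. For $\ell=2$ we even have $\operatorname{ord}_2y\ge2$.

The formal logarithm therefore gives $\operatorname{ord}_\ell(my)=\operatorname{ord}_\ell m+\operatorname{ord}_\ell y$. By (10) the point $my$ lies in $\mathbf Tx$, so $\operatorname{ord}_\ell x\le\operatorname{ord}_\ell(my)$. We apply (8) and Lemma 2.5(b) and sum over $\ell$. This gives
$$\sum_{\ell\in S}\lambda_\ell\le\log m+p^{O(1)}\sum_{\ell\in S}\ell^2.\tag{11}$$

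Next we treat the infinite place, where we may assume that $\lambda_\infty\ge3$. By (10), the vector $me_{\mathcal F}u-az_\infty$ is a period. Adding its complex conjugate, we get
$$2me_{\mathcal F}u-a(z_\infty+\bar z_\infty)\in\Lambda^+.$$

The covolume of $\mathbf T\omega^+$ is that of $\mathbf T$ times the product of the norms of the components of $\omega^+$. It is at least the covolume of $\Lambda^+$, which is at least $\exp(-p^{O(1)})$ by Lemma 2.1(b). It follows that $m_2=[\Lambda^+:\mathbf T\omega^+]$ is at most $\exp(p^{O(1)})$, and that every component of $\omega^+$ has norm at least $\exp(-p^{O(1)})$. So there is a $b\in\mathbf T$ with $|b|\le\exp(p^{O(1)}\eta)$ and
$$2m_2m\,e_{\mathcal F}u-b\omega^+=m_2a(z_\infty+\bar z_\infty).$$
The right hand side has norm at most $\exp(p^{O(1)}\eta-\lambda_\infty)$. We apply $e_{\mathcal F}$ and compare with Theorem 3.1, used with $p^{O(1)}\eta$ in place of $\eta$. The result is
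$$\lambda_\infty\le p^{O(1)}\eta^{15}.\tag{12}$$

Finally put $h'=h(P)/N$, so that $\eta\le2\log N+\log(h'+2)$. By Lemma 4.1, (11) and (12),
$$h'\le p^{O(1)}\Big((\log N)^{15}+(\log(h'+2))^{15}+\sum_{\ell\in S}\ell^2\Big).$$
The middle term contributes at most $h'/2$ unless $h'\le p^{O(1)}$. In either case we obtain the bound of Theorem 1.1. ∎
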